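\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\St}{\mathrm{St}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Quintic NLS on $\R\times M$]{Large data scattering for the quintic Schr\"odinger equation on the product of a line and a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every $H^1$ solution of the defocusing quintic Schr\"odinger equation on $\R\times M$ is global and scatters, for any surface $M$ of bounded geometry, compact or not. The metric need only be Lipschitz, so cylindrical waveguides with Dirichlet or Neumann conditions are included. The conclusion fails for some arbitrarily small, compactly supported perturbations of $\R\times\T^2$.
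\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian surface and let $\Delta=\partial_x^2+\Delta_M$ on $\R_x\times M_y$. This paper concerns the equation
\begin{equation}\label{NLS}
(i\partial_t+\Delta)u=F(u):=|u|^4u,\qquad u(0)=u_0\in H^1(\R\times M).
\end{equation}
A global solution \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\pm\infty$.

Hani and Pausader \cite{HP} asked whether scattering is governed by volume growth. On a $d$-dimensional manifold whose large balls of radius $r$ have volume $\sim r^g$, it should then hold for the powers $1+4/g\le p\le1+4/(d-2)$. For $d=3$ and $g=1$ only $p=5$ remains, and it is critical for both mass and energy. They proved scattering on $\R\times\T^2$, assuming a conjecture about a resonant system. That conjecture was later settled by Cheng, Guo and Zhao \cite{CGZ}. Scattering is also known on $\R^3$ \cite{CKSTT} and on $\R^2\times\T$ \cite{Z}.

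Much less is known for curved $M$. Tzvetkov and Visciglia \cite{TV} proved scattering on products for small data in anisotropic spaces that require more regularity than $H^1$ here. The critical theory on tori \cite{HTT,IP} and on $\mathbb S^1\times\mathbb S^2$ \cite{HS} uses arithmetic properties of the spectrum. We are not aware of a local theory for \eqref{NLS} in $H^1$ when $M$ is a general closed surface or a bounded planar domain.

Let $M$ be a connected smooth surface without boundary, with a Lipschitz metric. We call $M$ \emph{$r$-regular} if every point is the center of a chart $B(0,r)\subset\R^2\to M$ in which the metric equals the identity at $0$ and has Lipschitz constant at most $1/(10r)$. Every closed surface is $r$-regular for some $r$. So is every complete smooth surface with bounded curvature and positive injectivity radius, by harmonic coordinates \cite{JK}. We set
\[
L(u)=\int_{\R\times M}\Big(\frac{|u|^2}{2r^2}+\frac{|\nabla u|^2}2+\frac{|u|^6}6\Big).
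\]

\begin{theorem}\label{Main}
There is a function $\Lambda:[0,\infty)\to[0,\infty)$ with the following property. If $M$ is $r$-regular and $u_0\in H^1(\R\times M)$, then \eqref{NLS} has a unique solution $u\in C(\R;H^1)$ with $F(u)\in L^1_{loc}(\R;H^1)$. This solution scatters, and
\[
\|u\|_{L^5_tL^{10}_xL^\infty_y(\R\times\R\times M)}\le\Lambda(L(u_0)).
\]
\end{theorem}

The function $\Lambda$ does not depend on $M$. Nothing is assumed about the spectrum or the geodesic flow.

\begin{corollary}\label{Bdry}
Let $\Omega$ be a compact smooth surface with boundary, or a planar domain with smooth compact boundary. On $\R\times\Omega$, solutions of \eqref{NLS} are global and scatter, both with Dirichlet conditions in $H^1_0$ and with Neumann conditions in $H^1$.
\end{corollary}

The product structure cannot be replaced by a hypothesis on volume growth. In particular, the question of \cite{HP} has a negative answer for general manifolds.

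\begin{proposition}\label{Counter}
There are metrics on $\R\times\T^2$, flat outside a compact set and arbitrarily $C^\infty$-close to the flat metric, for which the defocusing quintic equation has non-scattering solutions of arbitrarily small $H^1$ norm.
\end{proposition}

In place of the resonant system of \cite{HP} we use a class of systems
\begin{equation}\label{SS}
(i\partial_t+\partial_x^2)v=R(t,v),\qquad v(t,x)\in\HH_1 .
\end{equation}
Here $\HH_1\subset\HH_0$ are separable complex Hilbert spaces with $|f|_0\le|f|_1$, and $R(t,f)=R(t;f,\dots,f)$. The map $R(t;\cdot):\HH_1^5\to\HH_1$ is measurable in $t$, linear in its odd arguments and antilinear in its even ones. Fix $A_0\ge1$. We call $R$ \emph{$\eps$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] $|R(t;f_1,\dots,f_5)|_1\le A_0\prod_j|f_j|_1$ and $|R(t,f)|_1\le A_0|f|_1^{14/3}|f|_0^{1/3}$.
\item[(A2)] $V(t,f):=\frac16\langle R(t,f),f\rangle_0$ is real and nonnegative, and its differential in $f$ is $\re\langle R(t,f),\cdot\rangle_0$.
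\item[(A3)] $|\im\langle R(t,f),f\rangle_1|\le\eps|f|_1^6$.
\end{itemize}

\begin{theorem}\label{SSThm}
For all $A_0$ and $m$ there are $\eps,C>0$ such that, if $R$ is $\eps$-admissible and $\|v(0)\|_{L^2_x\HH_1}^2\le m$, then the solution of \eqref{SS} is global and
$\|R(t,v)\|_{L^1_tL^2_x\HH_1}\le C\|v(0)\|_{L^2_x\HH_1}$.
\end{theorem}

This contains Dodson's theorem in one dimension \cite{D1} and the conjecture of \cite{HP}; neither is used in the proof. The system \eqref{SS} has no conserved energy. For example, it includes the scalar nonlinearity $c(t)|v|^4v$ for any bounded measurable $c\ge0$. We do not treat products of dimension $d\ge4$.

The proof of Theorem \ref{Main} has three parts.

\subsection{Global Strichartz estimates}
The one-dimensional Strichartz estimates would close the local theory if $H^1(M)$ embedded in $L^\infty(M)$. We recover this endpoint from the dispersion on $M$ over very short times. That dispersion is obtained by freezing coefficients, as in \cite{An,BSS,BGT}.

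\subsection{Euclidean and large-scale profiles}
We count concentrations and do not use a profile decomposition. Those at small scales are counted with weak limits and \cite{CKSTT}; weak limits were used in place of stability theory on tori by Kwak \cite{Kw}. The interaction Morawetz estimate \cite{CGT,PV} disposes of those at scale one. At large scales we use a normal form, as in \cite{HP}, but we average only over a finite time. This avoids small divisors and leads to \eqref{SS}.

\subsection{Induction on mass}
Theorem \ref{SSThm} is proved by Bourgain's induction \cite{B,CKSTT}, together with Dodson's long-time estimates and truncated Morawetz inequality \cite{D1,D2}. The long-time estimate follows from one bilinear virial identity, in the spirit of \cite{D2,IT,PV,TZ}, applied to the whole low-frequency part of the solution. Dodson's argument excludes frequency cascades by conservation of energy. We use the pseudo-conformal symmetry and a self-similar Morawetz functional instead.

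Section \ref{SecNot} fixes notation. Sections \ref{SecStr} and \ref{SecLWP} contain the linear and local theory. Section \ref{SecPro} deduces Theorem \ref{Main} from Theorem \ref{SSThm}, which is proved in Section \ref{SecInd}. Proposition \ref{Counter} is proved in the appendix.

\section{Notation and function spaces}\label{SecNot}

\subsection{Notations}
After scaling we may assume $r=1$. Implicit constants never depend on $M$.

Fix an even smooth function $\varphi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $D=-i\partial_x$, put $v_{\le\lambda}=\varphi(D/\lambda)v$ and $v_{>\lambda}=v-v_{\le\lambda}$. For an interval $Q$, put $P_Q=\mathbf 1_Q(D)$. ``Frequency'' refers to $D$ unless stated otherwise. For dyadic $K,N\ge1$, $u_{K,N}$ is the Littlewood--Paley piece, built from $\varphi$, on which $\langle D\rangle\sim K$ and $\langle\sqrt{-\Delta_M}\rangle\sim N$.

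\subsection{Function spaces}
For $v(t,x)$ with values in a Hilbert space, $|v|$ is its norm and $L^qL^p$ means $L^q_t(I;L^p_x)$. We write
\[
\|v\|_{\St}=\|v\|_{L^\infty L^2}+\|v\|_{L^4L^\infty},\qquad
\|v\|_{X}=\|v(t_0)\|_2+\|(i\partial_t+\partial_x^2)v\|_{L^1L^2},
\]
and $\DD G=\int_{t_0}^te^{i(t-s)\partial_x^2}G(s)\,ds$, where $t_0\in I$. By H\"older's inequality, $\St$ controls $L^6L^6$ and $W:=L^5L^{10}$. The Strichartz estimate $\|v\|_\St\lesssim\|v\|_X$ holds for Hilbert-valued functions.

Minkowski's inequality gives two further facts. Multilinear space-time estimates for free solutions extend to $X$. Also $\sum_j\|P_jv\|_X^2\lesssim\|v\|_X^2$ for uniformly bounded multipliers $P_j$ with boundedly overlapping supports.

On $\R\times M$ we use the norms
\[
\|u\|_{X^1}=\|u(t_0)\|_{H^1}+\|(i\partial_t+\Delta)u\|_{L^1H^1},\qquad S=L^5_tL^{10}_xL^\infty_y,\qquad Y_q=L^q_{t,x}L^2_y.
\]
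The group $e^{it\Delta_M}$ is unitary on $L^2(M)$ and $H^1(M)$. Hilbert-valued estimates therefore apply to $u$ through $e^{-it\Delta_M}u$.

If the frequency supports of $v$ and $w$ are at distance $\ge d$, then
\begin{equation}\label{Bil}
\big\||v||w|\big\|_{L^2L^2}\lesssim d^{-1/2}\|v\|_X\|w\|_X.
\end{equation}
For free solutions this is Plancherel's theorem after the change of variables $(\xi,\xi')\mapsto(\xi-\xi',\xi^2-\xi'^2)$, which is injective off the diagonal and has Jacobian $2|\xi-\xi'|$. Suppose also that $v$ has frequencies in an interval of length $\lambda$. Then the product is $O(\lambda^{1/2}\|v\|_X\|w\|_X)$ in $L^4L^\infty$ and $O(\|v\|_X\|w\|_X)$ in $L^2L^\infty$. H\"older's inequality with weights $\frac25,\frac25,\frac15$ gives
\begin{equation}\label{Bil2}
\big\||v||w|\big\|_{L^{5/2}L^5}\lesssim(\lambda/d)^{1/5}\|v\|_X\|w\|_X.
\end{equation}

\begin{lemma}\label{CK}
Let $(q,p)$ be $(2,2)$ or $(5,5/3)$, let $P$ be a bounded real multiplier, and let $\omega(t,x)\ge0$. Suppose that $\|\omega e^{it\partial_x^2}Pf\|_{L^qL^p}\le\kappa\|f\|_2$ for all $f$. If $|G|\le\omega g$, then $\|\DD PG\|_\St\lesssim\kappa\|g\|_{L^{q'}L^{p'}}$.
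\end{lemma}

\begin{proof}
By duality, $h\mapsto\int e^{-is\partial_x^2}P(\omega h)\,ds$ maps $L^{q'}L^{p'}$ to $L^2$ with norm at most $\kappa$. This gives the $L^\infty L^2$ bound. Since $q'<4$, the Strichartz estimate and the Christ--Kiselev lemma \cite{ChK} give the $L^4L^\infty$ bound.
\end{proof}

The next lemma is a variant of the refined Strichartz inequality \cite{BV}.

\begin{lemma}\label{Amp}
Given $A,c>0$ there is $c'>0$ with the following property. If $\|v\|_{X(I)}\le A$ and $\iint_{\{|v|^2\le N\}}|v|^6\ge c$, then some interval $Q$ of length at most $N/c'$ satisfies $\|P_Qv\|_{L^6L^6}\ge c'$ and $\|P_Qv\|_{L^\infty L^2}\ge c'$.
\end{lemma}

\begin{proof}
Cut the frequency axis into intervals of length $\ell=N/\beta$ and write $v=\sum v_j$ accordingly. Put $c_j=\|v_j\|_X$ and $\sigma=\sup\|v_j\|_{L^6L^6}$. Let $O=\sum_{|j-k|\ge2}\langle v_j,v_k\rangle$. The change of variables above gives $\|O\|_{L^2L^2}\lesssim\ell^{-1/2}A^2$. Since $|v|^2\le3\sum|v_j|^2+|O|$, we have
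\[
|v|^6\lesssim\Big(\sum|v_j|^2\Big)^3+|v|^2|O|^2 .
\]
The last term contributes $O_A(\beta)$ on $\{|v|^2\le N\}$.

Expand the cube and fix $n\ge2$. A triple $(j,k,l)$ of diameter at least $n$ contributes $O(c_j^2c_k^2c_l^2/n)$, by \eqref{Bil} for the extreme indices and Bernstein's inequality for the third. The remaining triples contribute $O(n^2\sum\|v_j\|_{L^6L^6}^6)$. Thus $c\lesssim_A\beta+n^{-1}+n^2\sigma^4$. Taking $\beta$ small and $n$ large bounds $\sigma$ from below. Finally, $\|v_j\|_{L^6L^6}^6\le\|v_j\|_{L^4L^\infty}^4\|v_j\|_{L^\infty L^2}^2$.
\end{proof}

\section{Global Strichartz estimates}\label{SecStr}

\begin{theorem}\label{Stri}
On every time interval,
\[
\|u\|_S^2\lesssim\|u\|_{X^1}\sup_{K,N}\|u_{K,N}\|_S\lesssim\|u\|_{X^1}^2.
\]
\end{theorem}

We start on the surface. Interior $H^2$ regularity holds for Lipschitz coefficients \cite[Theorem 8.8]{GT}. Let $N\ge1$, and let $f$ have $\sqrt{-\Delta_M}$-spectrum in $[0,2N]$. The Gagliardo--Nirenberg inequality in each chart gives
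\begin{equation}\label{Bern}
\|f\|_\infty\lesssim N\|f\|_2,\qquad\|f\|_\infty\lesssim N^{2/3}\|f\|_4^{2/3}\|f\|_2^{1/3}.
\end{equation}

\begin{lemma}\label{Surf}
For such $f$ and any bounded interval $J$,
\[
\|e^{it\Delta_M}f\|_{L^6(J;L^\infty(M))}\lesssim N^{2/3}(1+N^{3/2}|J|)^{1/6}\|f\|_2.
\]
\end{lemma}

\begin{proof}
Put $w=e^{it\Delta_M}f$. By \eqref{Bern} and subdivision, it suffices to prove $\|w\|_{L^4(J\times M)}\lesssim\|f\|_2$ when $|J|\le N^{-3/2}$.

Let $\ell=N^{-1/2}/100$ and choose a maximal $\ell$-separated set $\{y_j\}$. In the chart centered at $y_j$, let $\chi_j$ be a cutoff at scale $\ell$ that equals $1$ on the ball $B(y_j,\ell)$. Let $\Delta_0$ be the flat Laplacian of this chart. The metric differs from the identity by $O(\ell)$ on the support of $\chi_j$, so
\[
|(i\partial_t+\Delta_0)(\chi_jw)|\lesssim\ell|\nabla^2w|+\ell^{-1}|\nabla w|+\ell^{-2}|w|
\]
there. By interior regularity at scale $\ell$ and bounded overlap, the $\ell^2_jL^2$ norm of the left side is
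$O(\ell N^2+\ell^{-1}N+\ell^{-2})\|f\|_2=O(N^{3/2})\|f\|_2$.
The $L^4$ Strichartz estimate on $\R^2$ and Minkowski's inequality give $\sum_j\|\chi_jw\|_{L^4}^2\lesssim\|f\|_2^2$.
\end{proof}

Summing over $N$, we obtain for intervals $J$ of length one
\begin{equation}\label{Unit}
\|e^{it\Delta_M}f\|_{L^6(J;L^\infty)}\lesssim\|f\|_2^{1/12}\|f\|_{H^1}^{11/12},\qquad f\in H^1(M).
\end{equation}

\begin{lemma}\label{Aniso}
Let $1\le K\le N$. If $f$ has frequencies in an interval of length $O(K)$ and $\sqrt{-\Delta_M}$-spectrum in $[0,2N]$, then
\[
\|e^{it\Delta}f\|_{L^6_{t,x}L^\infty_y}\lesssim(K/N)^{1/12}N\|f\|_2.
\]
\end{lemma}

\begin{proof}
By Galilean invariance we may center the interval at $0$. Put $g=e^{it\partial_x^2}f$, an $L^2(M)$-valued function, and let $|J|=K^{-2}$. For $t,t_0\in J$ we have $g(t,x)=g(t_0,x)+i\int_{t_0}^tg_{xx}(s,x)\,ds$. Apply Lemma \ref{Surf} and Minkowski's inequality for fixed $x$, and then average over $t_0$:
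\[
\|e^{it\Delta_M}g(t,x)\|_{L^6_t(J;L^\infty_y)}\lesssim N^{2/3}(K^2+N^{3/2})^{1/6}\big\||g|+K^{-2}|g_{xx}|\big\|_{L^6_t(J)}.
\]
The constant is $O(N(K/N)^{1/12})$. Take sixth powers, integrate in $x$, sum over a partition of $\R$ into such intervals, and apply the Strichartz estimate to $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stri}]
For $\alpha=(K,N)$, put $U_\alpha=\|u_\alpha\|_{L^\infty_y}$, $c_\alpha=\|u_\alpha\|_{X^1}$ and $d_\alpha=d(K,N)=\min(K/N,N/K)$. By \eqref{Bern}, $\|U_\alpha\|_\St\lesssim\min(1,N/K)c_\alpha$. Interpolating with Lemma \ref{Aniso} when $K\le N$ gives
\begin{equation}\label{Block}
\|U_\alpha\|_W\lesssim d_\alpha^{1/20}c_\alpha .
\end{equation}
For $\beta=(K',N')$, \eqref{Bern} and \eqref{Bil2} give $\|U_\alpha U_\beta\|_{L^{5/2}L^5}\lesssim d(K,K')^{1/5}c_\alpha c_\beta$. Taking the geometric mean with \eqref{Block},
\[
\|U_\alpha U_\beta\|_{L^{5/2}L^5}\lesssim w_{\alpha\beta}c_\alpha c_\beta,\qquad w_{\alpha\beta}=(d_\alpha d_\beta d(K,K'))^{1/40}.
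\]
Let $\sigma=\sup\|U_\alpha\|_W$. In a product of four factors, use this bound on one pair and bound the other two factors by $\sigma$. The geometric mean over the four cyclically adjacent pairs gives
\[
\|u\|_S^4\lesssim\sigma^2\sum_{\alpha_1,\dots,\alpha_4}(w_{\alpha_1\alpha_2}w_{\alpha_2\alpha_3}w_{\alpha_3\alpha_4}w_{\alpha_4\alpha_1})^{1/4}\sum_{i=1}^4c_{\alpha_i}^2\lesssim\sigma^2\|u\|_{X^1}^2,
\]
because $\sup_\alpha\sum_\beta w_{\alpha\beta}^{1/4}<\infty$.
\end{proof}

\begin{lemma}\label{Inv}
Suppose that $\|u\|_{X^1(I)}\le A$, that $\|u\|_{S(I)}\ge1$, and that $\|u\|_{Y_6(I)}$ is small enough in terms of $A$. Then there are $K,N$ such that, with constants depending on $A$,
\[
K\sim N\gtrsim\|u\|_{Y_6}^{-1},\qquad|I|\gtrsim N^{-2},\qquad\|u_{K,N}\|_{L^\infty(I\times\R\times M)}\gtrsim N^{1/2}.
\]
\end{lemma}

\begin{proof}
Theorem \ref{Stri} gives $\alpha=(K,N)$ with $\|U_\alpha\|_W\gtrsim1$, and \eqref{Block} forces $K\sim N$. Since $U_\alpha$ is bounded in $L^4L^\infty$, we get $\|U_\alpha\|_{L^6L^6}\gtrsim1$. By Bernstein's inequality, $\|U_\alpha\|_{L^6L^6}\lesssim N\|u\|_{Y_6}$ and $\|U_\alpha\|_{L^6L^6}^6\lesssim N^2|I|$. This proves the first two claims.

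Next cut the frequency support of $u_\alpha$ into $O(1/\beta)$ intervals $Q$ of length $\beta N\ge1$, and put $U_Q=\|P_Qu_\alpha\|_{L^\infty_y}$. Then $U_\alpha^2\le3\sum U_Q^2+O$, where $O$ is the sum of $U_QU_{Q'}$ over distinct nonadjacent pairs. Lemma \ref{Aniso} gives $\|\sum U_Q^2\|_{L^3L^3}\lesssim\beta^{1/6}$, and \eqref{Bil} gives $\|O\|_{L^2L^2}\lesssim_\beta N^{-1/2}$. As in Lemma \ref{Amp},
\[
1\lesssim\beta^{1/2}+C_\beta N^{-1}\sup U_\alpha^2.
\]
Choose $\beta$ small in terms of $A$.
\end{proof}

\section{Local well-posedness and stability}\label{SecLWP}

\subsection{Contraction argument}
A solution is required to lie in $X^1$, or in $X$ for \eqref{SS}, on compact time intervals.

\begin{proposition}\label{LWP}
Equation \eqref{NLS} has a unique maximal solution, which conserves mass and energy and satisfies
\begin{equation}\label{Ctrl}
\|u\|_{X^1(I)}\lesssim L(u)^{1/2}(1+\|u\|_{S(I)}^5).
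\end{equation}
If its $S$ norm is finite on its lifespan, it is global and scatters.
\end{proposition}

\begin{proof}
H\"older's inequality and Theorem \ref{Stri} give $\|F(u)\|_{L^1H^1}\lesssim\|u\|_S^4\|u\|_{X^1}$ and
\[
\|F(u)-F(v)\|_{L^1H^1}\lesssim(\|u\|_S+\|v\|_S)^3(\|u\|_{X^1}+\|v\|_{X^1})\|u-v\|_{X^1}.
\]
So the Duhamel map contracts on $\{\|u\|_{X^1}\le2\|u_0\|_{H^1},\ \|u\|_S\le2\delta\}$ whenever $\|e^{it\Delta}u_0\|_{S(I)}\le\delta$ and $\delta$ is small in terms of $\|u_0\|_{H^1}$. The same estimate gives uniqueness. Since $F(u)\in L^1H^1$, the usual computations for the conservation laws are valid. Splitting $I$ into intervals of small $S$ norm gives \eqref{Ctrl}. Then $e^{-it\Delta}u(t)$ converges in $H^1$ at both ends of the lifespan, which proves the last claim.
\end{proof}

For \eqref{SS}, the \emph{mass} is $\|v(t)\|_{L^2\HH_1}^2$. We put $d\mu=|v|_0^6\,dx\,dt$ and $\mu(I)=\mu(I\times\R)$.

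\begin{proposition}\label{LWPSS}
System \eqref{SS} has a unique maximal solution, which extends as long as its $X$ norm stays bounded. Let the mass at time $t_0$ be at most $m$. If $m$ is small, or if $\mu(I)\le\delta(m)$, then $\|v\|_{X(I)}\le2\|v(t_0)\|_2$. The mass varies on $I$ by at most $2\eps\iint|v|_1^6$.
\end{proposition}

\begin{proof}
The first bound in (A1) gives $\|R(t,v)\|_{L^1L^2}\lesssim\|v\|_W^5$ and the corresponding difference estimate, so the contraction argument applies. The second gives $\|R(t,v)\|_{L^1L^2}\lesssim\mu(I)^{1/30}\|v\|_X^{24/5}$. A continuity argument yields the $X$ bound. The last claim is (A3).
\end{proof}

\subsection{Morawetz identities}
Put $F_t(f)=e^{-it\Delta_M}F(e^{it\Delta_M}f)$. Then $v=e^{-it\Delta_M}u$ solves $(i\partial_t+\partial_x^2)v=F_t(v)$, and $F_t$ satisfies (A2) with $\HH_0=L^2(M)$.

Let $u$ have bounded frequency support and solve $(i\partial_t+\partial_x^2)u=\NN(t,u)+G$, where $\NN$ is $R$ or $F_t$. Define
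\[
\rho=|u|_0^2,\quad p=\im\langle u_x,u\rangle_0,\quad s=2\im\langle G,u\rangle_0,\quad\sigma=\re\langle G,u_x\rangle_0-\re\langle G_x,u\rangle_0 .
\]
By (A2),
\[
\rho_t=-2p_x+s,\qquad p_t=\partial_x\big(\tfrac12\rho_{xx}-2|u_x|_0^2-4V\big)+\sigma.
\]
For $f$ odd and $\Phi$ even, both evaluated at $x_1-x_2$, put
\[
\PP[f]=\iint f\,p(x_1)\rho(x_2),\qquad\QQ[\Phi]=\iint\Phi\,\rho(x_1)\rho(x_2).
\]
Integration by parts gives
\begin{align}
\tfrac d{dt}\QQ[\Phi]&=4\PP[\Phi']+2\iint\Phi\,s(x_1)\rho(x_2),\label{dQ}\\
\tfrac d{dt}\PP[f]&=\iint f'\Big\{\tfrac12\rho_x(x_1)\rho_x(x_2)+(2|u_x|_0^2+4V)(x_1)\rho(x_2)-2p(x_1)p(x_2)\Big\}\notag\\
&\quad+\iint f\,\{\sigma(x_1)\rho(x_2)+p(x_1)s(x_2)\}.\label{dP}
\end{align}
Since $p^2\le\rho|u_x|_0^2$ and $V\ge0$, a term $2\delta_0$ in $f'$ contributes at least
\begin{equation}\label{Pos}
\int\rho_x^2\,dx\gtrsim\|\rho\|_1^{-2}\int\rho^4\,dx .
\end{equation}

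For a solution of \eqref{NLS}, apply this to $v_{\le\lambda}$ with $f=\sgn$. As $\lambda\to\infty$, the error $G$ tends to $0$ in $L^1_tH^1_xL^2_y$ on compact intervals, by the difference estimate in Proposition \ref{LWP}. Hence, on the whole lifespan,
\begin{equation}\label{Mor}
\|u\|_{Y_8}\lesssim L(u)^{1/2}.
\end{equation}

\subsection{Stability}
We say that $a$ solves $(i\partial_t+\partial_x^2)a=\NN(t,a)$ \emph{up to $\gamma$} if the difference $e$ of the two sides satisfies $\|\DD e\|_\St\le\gamma$ for every choice of $t_0$.

\begin{lemma}\label{Stab}
Let $a$ solve \eqref{SS} up to $\gamma$, and let $v$ be an exact solution with $v(t_0)=a(t_0)$. If both are bounded by $A$ in $W(\HH_1)$, then $\|a-v\|_\St\le C(A)\gamma$. Here the error and the difference are measured in $\HH_1$. They may both be measured in $\HH_0$ if
\begin{equation}\label{Lip0}
|R(t,f)-R(t,f')|_0\lesssim|f-f'|_0(|f|_1+|f'|_1)^4.
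\end{equation}
\end{lemma}

\begin{proof}
On each interval $J\ni t_0$ we have $\|a-v\|_{\St(J)}\le\gamma+C\big\||a-v|(|a|_1+|v|_1)^4\big\|_{L^1L^2(J)}$. Split $I$ into $C(A)$ intervals on which $a$ and $v$ are small in $W$, and induct.
\end{proof}

The next lemma is used in two settings:
\begin{itemize}
\item[(i)] $\NN=R$, and $|f|=\|f\|_t=|f|_1$;
\item[(ii)] $\NN=F_t$, $|f|=\|f\|_{L^2(M)}$, and $\|f\|_t=\|e^{it\Delta_M}f\|_{L^\infty(M)}$.
\end{itemize}
In both, $|\NN(t,f)-\NN(t,f')|\lesssim|f-f'|(\|f\|_t+\|f'\|_t)^4$.

\begin{lemma}\label{Gap}
Given $A,\gamma>0$ there is $K$ with the following property. Let $v$ solve $(i\partial_t+\partial_x^2)v=\NN(t,v)$, with $\|v\|_X+\big\|\|v\|_t\big\|_W\le A$. For every $\lambda_0>0$ there is $\lambda\in[\lambda_0,K\lambda_0]$ such that $a=v_{\le\lambda}$ solves the same equation up to $\gamma$. In setting (i), so does $b=v_{>\lambda}$.
\end{lemma}

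\begin{proof}
Let $\theta$ be small; constants may depend on $A$. By square summability, there is $\lambda\in[\lambda_0,K(A,\theta)\lambda_0]$ such that the part of $v$ with $\lambda/10\le|D|\le\lambda/\theta$ has $X$ norm at most $\theta$. By \eqref{Bil2}, every $w$ with frequencies in $[-2\lambda,2\lambda]$ then satisfies
\begin{equation}\label{GapBil}
\big\||b||w|\big\|_{L^{5/2}L^5}\lesssim\theta^{1/5}\|w\|_X,\qquad\big\||b||w|\big\|_{L^5L^{5/3}}\lesssim\theta^{1/10}\|w\|_X.
\end{equation}
The second bound follows from the first by interpolation with $L^\infty L^1$.

With $P=\varphi(D/\lambda)$, the error for $a$ is
\[
e=P(\NN(v)-\NN(a))-(1-P)\big(\NN(a)-\NN(v_{\le\lambda/10})\big),
\]
because $\NN(v_{\le\lambda/10})$ has frequencies in $[-\lambda,\lambda]$. The second term is $O(\theta)$ in $L^1L^2$. For the first, use Lemma \ref{CK} with $\omega=|b|$ and $g=C(\|v\|_t+\|a\|_t)^4\in L^{5/4}L^{5/2}$. This gives $\|\DD e\|_\St\lesssim\theta^{1/10}$.

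The error for $b$ is $\NN(v)-\NN(a)-\NN(b)-e$. In setting (i), the first three terms together are $O(|a||b|(|a|+|b|)^3)$, which is $O(\theta^{1/5})$ in $L^1L^2$ by \eqref{GapBil}.
\end{proof}

\section{Nonlinear analysis of profiles}\label{SecPro}

In this section $u$ solves \eqref{NLS} on a compact interval $I$, with $L(u)\le L$, and $M$ is any $1$-regular surface. Constants may depend on $L$. Dependence on the integer $J$ below is always shown.

\subsection{Euclidean profiles}
We use the main result of \cite{CKSTT} in the following form.

\begin{theorem}\label{Eucl}
Data in $\dot H^1(\R^3)$ of energy at most $L$ lead to a global solution $U$ of $(i\partial_t+\Delta)U=F(U)$. It is unique in $C_t\dot H^1\cap L^{10}_{t,x}$ on each interval, conserves the energy, satisfies $\|U\|_{L^{10}(\R\times\R^3)}\le C(L)$, and scatters in $\dot H^1$.
\end{theorem}

\begin{proposition}\label{EuclProp}
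There are $\eps,A>0$, depending only on $L$, such that $\|u\|_{Y_6(I)}\le\eps$ implies $\|u\|_{S(I)}\le A$.
\end{proposition}

\begin{proof}
Suppose not. For every integer $J$ there are then solutions $u_n$ on $[0,T_n]\times\R\times M_n$ with $\|u_n\|_{Y_6}\to0$ and $\|u_n\|_S^5=J$. We show that $J\lesssim1$, passing to subsequences freely.

Cut $[0,T_n]$ into $J$ intervals of unit $S$ norm. On the $j$th one, \eqref{Ctrl} and Lemma \ref{Inv} give $K^j_n\sim N^j_n\to\infty$ and a point $(t_n^j,z_n^j)$ at which
\begin{equation}\label{Bubble}
|(u_n)_{K^j_n,N^j_n}(t,z^j_n)|\gtrsim(N_n^j)^{1/2}.
\end{equation}
Since $\partial_tu_n$ is bounded in $H^{-1}$, the left side has time derivative $O((N^j_n)^{5/2})$. So \eqref{Bubble} holds for all $t$ in a subinterval $B^j_n\ni t^j_n$ of length $\sim(N^j_n)^{-2}$.

For each pair $j,k$, we may assume that
\[
|\log(N^j_n/N^k_n)|+(N^j_n)^2|t^j_n-t^k_n|+N^j_n\operatorname{dist}(z^j_n,z^k_n)
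\]
is bounded or tends to infinity. Boundedness is an equivalence relation. We bound the size of each class, and then the number of classes.

\medskip
{\bf Step 1: the size of a class.}
Let $(N_n,t_n,z_n)$ represent the class. Either $N_n^2t_n\to\infty$, or $N_n^2t_n$ is bounded and we replace $t_n$ by $0$. In the product chart centered at $z_n$, put
\[
U_n(\tau,\zeta)=N_n^{-1/2}u_n(t_n+\tau/N_n^2,\zeta/N_n).
\]
The rescaled metrics converge locally uniformly to the flat one. The norms $\|U_n\|_6$ and $\|\nabla U_n\|_2$ are bounded, and $\partial_\tau U_n$ is bounded in $H^{-1}_{loc}$. Hence $U_n\to U$ in $C_{loc}L^p_{loc}$ for $p<6$, on a time interval $[0,b)$ or $(-\infty,b)$. The limit solves the equation on $\R^3$ in distributions and has energy at most $L$. By \eqref{Ctrl} and Fatou's lemma, $\nabla F(U)\in L^1L^2$. Strichartz estimates then give $U\in C\dot H^1\cap L^{10}$, so $U$ is the solution of Theorem \ref{Eucl}.

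The same compactness argument applies to the linear flow $e^{is\Delta_M/N_n^2}$. It shows that $e^{is\Delta_M/N_n^2}u_n$, rescaled at a fixed time $\tau$, converges weakly to $e^{is\Delta_y}U(\tau)$. The projectors in \eqref{Bubble} are averages of this flow and of translations in $x$ against Schwartz functions, so they pass to the limit. The projected functions are bounded in $H^2_{loc}$, hence converge locally uniformly.

Thus \eqref{Bubble} holds for $U$ at some scale $\nu_j$, on a time interval $B^j$ of length $\sim\nu_j^{-2}$. By Bernstein's inequality, $\|U\|_{L^{10}(B^j\times\R^3)}\gtrsim1$ and $\|\nabla U(\tau)\|_2\gtrsim1$ for $\tau\in B^j$. The $B^j$ have disjoint interiors, so the class has $O(1)$ elements. By conservation of energy, $\|\nabla U(\tau)\|_2\sim1$ for all $\tau$.

\medskip
{\bf Step 2: each class is visible in the initial data.}
If $t_n=0$, put $\tau_0=0$. Otherwise let $\gamma>0$, and use scattering and the Strichartz estimate to choose $\tau_0<0$ with
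\[
\|\nabla e^{is\Delta}U(\tau_0)\|_{L^5_s((-\infty,0);L^{10}_xL^2_y)}<\gamma.
\]
Choose $\psi\in C_c^\infty(\R^3)$ so close to $U(\tau_0)$ in $\dot H^1$ that $\|\nabla\psi\|_2\lesssim1$ and $|\langle\nabla U(\tau_0),\nabla\psi\rangle|\gtrsim1$. In the second case we also require $\psi$ to satisfy the displayed bound. In the chart, put $\psi_n=N_n^{1/2}\psi(N_n\cdot)$, $s_n=t_n+\tau_0/N_n^2$ and $\phi_n=e^{-is_n\Delta}\psi_n$. Duhamel's formula gives
\begin{multline*}
|\langle\nabla u_n(s_n),\nabla\psi_n\rangle-\langle\nabla u_n(0),\nabla\phi_n\rangle|\\
\lesssim\|u_n\|_S^4\|\nabla u_n\|_{L^\infty L^2}\|\nabla e^{is\Delta}\psi_n\|_{L^5_s((-s_n,0);L^{10}_xL^2_y)}.
\end{multline*}
The last norm is unchanged when $\Delta$ is replaced by $\partial_x^2$, and $e^{is\partial_x^2}$ preserves the support in $y$. It is therefore comparable to the Euclidean norm, and the right side is $O_J(\gamma)$. Taking $\gamma$ small, we get $|\langle\nabla u_n(0),\nabla\phi_n\rangle|\gtrsim1$ and $\|\nabla\phi_n\|_2\lesssim1$ for large $n$.

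\medskip
{\bf Step 3: orthogonality.}
Consider two classes, and mark the second with primes. With $s=s_n'-s_n$,
\[
\langle\nabla\phi_n,\nabla\phi_n'\rangle=-\langle e^{is\Delta}\psi_n,\Delta\psi_n'\rangle .
\]
In this step constants may depend on $\psi,\psi'$. We have $\|\psi_n\|_2\lesssim N_n^{-1}$ and $\|\Delta\psi'_n\|_2\lesssim N_n'$. Up to symmetry there are three cases.
\begin{itemize}
\item If $N_n/N'_n\to\infty$, the pairing is $O(N_n'/N_n)$.
\item If $N_n\sim N_n'$ and $N_n^2|s|\to\infty$, the dispersive estimate $L^1_xL^2_y\to L^\infty_xL^2_y$ bounds it by $O((N_n^2|s|)^{-1/2})$.
\item Otherwise $|s|\lesssim N_n^{-2}$, and the supports are at a distance $d_n$ with $N_nd_n\to\infty$. Let $\chi=\min(1,\operatorname{dist}(\cdot,\operatorname{supp}\psi_n)/d_n)$. Differentiating $\|\chi e^{is\Delta}\psi_n\|_2^2$ gives $\|\chi e^{is\Delta}\psi_n\|_2\lesssim|s|/d_n$. The pairing is then $O((N_nd_n)^{-1})$.
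\end{itemize}
In each case the pairing tends to $0$. By Step 2 and Bessel's inequality, there are $O(1)$ classes.
\end{proof}

\subsection{Large scale profiles}
Let $\HH_0=L^2(M)$ and $\HH_1=H^1(M)$. For $T\ge1$ define
\[
R(t,f)=\frac1T\int_t^{t+T}F_\tau(f)\,d\tau,
\]
with its natural quintilinear extension. By \eqref{Unit} and the product rule, $R$ satisfies \eqref{Lip0} and (A1), with an absolute constant $A_0$. It inherits (A2) from $F_\tau$. For $w=e^{i\tau\Delta_M}f$ with $f$ of bounded spectrum,
\[
\im\langle F_\tau(f),f\rangle_1=\im\langle\nabla F(w),\nabla w\rangle=-\frac16\frac d{d\tau}\int_M|w|^6.
\]
By Sobolev's inequality and density, (A3) holds with $\eps=O(1/T)$. We fix $T=T(L)$ so that Theorem \ref{SSThm} applies with $m=2L$.

\begin{lemma}\label{NF}
Let $\|u\|_{X^1}\le A$, $v=e^{-it\Delta_M}u$, and $a=v_{\le\lambda}$ with $\lambda\le1$. Then
\[
\|\DD(F_t(a)-R(t,a))\|_{\St(\HH_0)}\lesssim_A\lambda^2.
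\]
\end{lemma}

\begin{proof}
Let $B(t,f)=\int_t^{t+T}(1-\frac{\tau-t}T)F_\tau(f)\,d\tau$. This is a bounded quintilinear expression from $\HH_1$ to $\HH_0$, and $\partial_tB(t,f)=R(t,f)-F_t(f)$ for fixed $f$. Writing $B$ for $B(t,a(t,x))$,
\[
F_t(a)-R(t,a)=i(i\partial_t+\partial_x^2)B+d_fB[a_t]-iB_{xx}.
\]
By Bernstein's inequality, $|a|_1^4\lesssim_A\lambda^2$ pointwise. Hence $\|B\|_\St\lesssim_A\lambda^2$, which handles the first term. Since $B$ has frequencies $O(\lambda)$, we have $\|B_{xx}\|_{L^1L^2}\lesssim\lambda^2\|a\|_W^5$. Finally $a_t=ia_{xx}-i(F_t(v))_{\le\lambda}$, so
\[
\|d_fB[a_t]\|_{L^1L^2}\lesssim_A\lambda^2\big(\|a\|_W^5+\|F(u)\|_{L^1H^1}\big).\qedhere
\]
\end{proof}

\begin{proposition}\label{LSProp}
There are $\eps,A>0$, depending only on $L$, such that $\|u\|_{Y_8(I)}\le\eps$ implies $\|u\|_{Y_6(I)}\le A$.
\end{proposition}

\begin{proof}
Otherwise, for every integer $J$, there are solutions with $\|u_n\|_{Y_8}\to0$ and $\|u_n\|_{Y_6}^6=J$. Cut the time interval into $J$ intervals $I^j_n$ of unit $Y_6$ norm. By Proposition \ref{EuclProp} and \eqref{Ctrl}, the $X^1$ norm of $u_n$ is $O(1)$ on each $I_n^j$ and $O(J)$ on their union.

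Put $v_n=e^{-it\Delta_M}u_n$ and $N_n=\|u_n\|_{Y_8}^4\to0$. The set $\{|v_n|_0^2>N_n\}$ contributes at most $N_n$ to $\iint|v_n|_0^6$. Lemma \ref{Amp} therefore gives intervals $Q^j_n$, of length tending to $0$, with
\begin{equation}\label{Cluster}
\|P_{Q^j_n}v_n\|_{L^6(I^j_n\times\R;\HH_0)}\gtrsim1 .
\end{equation}
They remain bounded, because $\partial_xv_n$ is bounded in $X(I^j_n;\HH_0)$. After extraction, $Q_n^j$ converges to a point $\xi^j$.

Fix $\xi\in\{\xi^1,\dots,\xi^J\}$ and $\gamma>0$. After a Galilean transformation, $\xi=0$. Lemma \ref{Gap}(ii) gives $\lambda_n\to0$ such that $a_n=(v_n)_{\le\lambda_n}$ solves the equation with nonlinearity $F_t$ up to $\gamma$, and $Q_n^j\subset[-\lambda_n,\lambda_n]$ whenever $\xi^j=\xi$. By Lemma \ref{NF}, $a_n$ solves \eqref{SS} up to $2\gamma$ in $\HH_0$ for large $n$.

Let $m_\xi\le2L$ be the mass of $a_n$ at the initial time. Theorem \ref{SSThm} and Lemma \ref{Stab} give
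\[
\|a_n\|_{L^6_{t,x}\HH_0}\lesssim m_\xi^{1/2}+C(J)\gamma.
\]
The projections $P_Q$ are uniformly bounded on $L^6(\R;\HH_0)$. So \eqref{Cluster} yields
\[
\#\{j:\xi^j=\xi\}\lesssim m_\xi^3+C(J)\gamma^6.
\]
For large $n$, distinct values of $\xi$ give disjoint frequency supports, so $\sum_\xi m_\xi\le2L$. Summing over $\xi$ and taking $\gamma$ small gives $J\lesssim1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Main} and Corollary \ref{Bdry}}
By \eqref{Mor}, any compact subinterval of the lifespan splits into $C(L)$ intervals on which Proposition \ref{LSProp} applies. Each of these splits into $C(L)$ intervals on which Proposition \ref{EuclProp} applies. Thus $\|u\|_S\le C(L)$, and Proposition \ref{LWP} completes the proof of the theorem.

For the corollary, let $M$ be the double of $\Omega$. In boundary normal coordinates its metric is Lipschitz, so $M$ is $r$-regular for some $r$. Odd and even functions on $M$ correspond to Dirichlet and Neumann conditions on $\Omega$. The linear flow preserves parity, and so does \eqref{NLS}, by uniqueness. \qed

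\section{Induction on mass}\label{SecInd}

\subsection{Proof of Theorem \ref{SSThm}}
From now on $|\cdot|$ and all space-time norms refer to $\HH_1$ unless marked otherwise. The class of $\eps$-admissible systems is invariant under translations, scaling, Galilean transformations and time reversal (pass to the conjugate Hilbert spaces). It is also invariant under the pseudo-conformal transformation
\begin{equation}\label{PC}
\tilde v(s,x)=|s|^{-1/2}e^{ix^2/4s}v(t,x/s),\qquad s=-1/(t-t_*),\quad t>t_*.
\end{equation}
All these maps preserve the mass and the measure $\mu$. At corresponding points, $|\tilde v|_0^2=(t-t_*)|v|_0^2$.

Call $m$ \emph{good} if there are $\eps,C>0$ such that $\mu(I)\le C$ for every solution of an $\eps$-admissible system on a compact interval $I$ whose mass is at most $m$ at some time. By Proposition \ref{LWPSS}, small $m$ are good. The same proposition shows that Theorem \ref{SSThm} holds for good $m$, after $\eps$ is decreased so that the mass stays below $2m$.

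Suppose that the supremum $m_c$ of the good values is finite. Constants may now depend on $m_c$ and $A_0$. For each large $n$ there is a solution $v$ of an $n^{-2}$-admissible system on an interval of $\mu$-measure $3n$, with mass at most $m_c+1/n$ at some time. By Proposition \ref{LWPSS}, its mass is at most $m_c+O(1/n)$ throughout. Cut the interval into consecutive intervals $I_k$, $-n<k\le2n$, with
\[
\mu(I_k)=1,\qquad N_k:=|I_k|^{-1/2}.
\]
Then $\|v\|_{X(I_k)}\lesssim1$, and the mass is $\gtrsim1$ at all times. We always take $n$ large, and $o(1)$ refers to $n\to\infty$.

We need three propositions, whose proofs are given afterwards.

\begin{proposition}\label{Loc}
There are $\xi_1,\dots,\xi_n\in\R$ such that, for every $\eta>0$ and all sufficiently large $n$,
\[
\|\mathbf 1_{|D-\xi_k|>C(\eta)N_k}v(t)\|_2\le\eta,\qquad t\in I_{k-1}\cup I_k\cup I_{k+1},\quad1\le k\le n.
\]
\end{proposition}

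Fix a small $\eta$. On $I_{k\pm1}$, the part of $v$ outside this frequency window is $O(\eta^{1/3})$ in $L^6L^6$. By Bernstein's inequality, the part inside has $\iint|\cdot|^6\lesssim N_k^2|I_{k\pm1}|$. Hence $N_{k\pm1}\lesssim N_k$. Consecutive windows must also intersect, since each contains most of the mass. Thus
\begin{equation}\label{Drift}
N_{k+1}\sim N_k,\qquad|\xi_{k+1}-\xi_k|\lesssim N_k .
\end{equation}

Given a \emph{center} $\xi$, define $v_{\le\lambda}$ and $v_{>\lambda}$ with $D-\xi$ in place of $D$. A Galilean transformation moves the center to $0$. Put
\[
Z_I(\lambda)=\|v_{>\lambda}\|_{\St(I)}+\sup_{h\in\R}\big\||v_{>\lambda}(t,x+h)|\,|v(t,x)|^2\big\|_{L^2(I\times\R)}.
\]
In the next two statements, $1\le k_1\le k_2\le n$, $I=I_{k_1}\cup\dots\cup I_{k_2}$ and $K=\sum_{k=k_1}^{k_2}N_k$.

\begin{proposition}\label{LT}
There is $C_1$ such that, for any center $\xi_k$ with $k_1\le k\le k_2$, any $t_0\in I$ and any $\lambda\ge C_1K$,
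\[
Z_I(\lambda)\lesssim(K/\lambda)^2+\|v_{>K}(t_0)\|_2 .
\]
\end{proposition}

\begin{proposition}\label{Conv}
We have $K\lesssim N_{k_1}+N_{k_2}$.
\end{proposition}

We now derive a contradiction from these statements.

\medskip
{\bf Step 1: self-similar decay.}
Let $N_{k_*}$ be the smallest of $N_1,\dots,N_n$. After reversing time if necessary, $k_*\ge n/2$. For $k\le k_*$, Proposition \ref{Conv} gives $K_k:=\sum_{j=k}^{k_*}N_j\lesssim N_k$. So $K_{k+1}\le(1-c)K_k$, and $N_j\lesssim(1-c)^{j-k}N_k$ for $k\le j\le k_*$. Normalize so that $I_1=[1,2]$ and $\xi_{k_*}=0$. Then $N_{k_*}=o(1)$, and $t\lesssim N_k^{-2}$ for $t\in I_k$.

Fix a large integer $J$ and write $I_1\cup\dots\cup I_J=[1,T]$. By \eqref{Drift}, $\log T\lesssim J$ and $K_k\gtrsim_J1$ for $k\le J$. Apply Proposition \ref{LT} on $I_k\cup\dots\cup I_{k_*}$, with center $0$ and $t_0\in I_{k_*}$. By Proposition \ref{Loc}, $\|v_{>K_k}(t_0)\|_2=o(1)$. Hence
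\begin{equation}\label{Tail}
\|v_{>\lambda}\|_{\St(I_k)}\lesssim(N_k/\lambda)^2+o(1),\qquad\lambda\ge C_1K_k,\quad k\le J.
\end{equation}

Fix a large $\lambda$, and put $u=v_{\le\lambda}$ and $G=R(t,v)_{\le\lambda}-R(t,u)$. Summing \eqref{Tail} over dyadic frequencies gives, for large $n$,
\begin{equation}\label{H1}
\|u_x(t)\|_2\lesssim t^{-1/2},\qquad1\le t\le T.
\end{equation}
The function $G$ has frequencies $O(\lambda)$, and it vanishes when $v$ is replaced by $v_{\le\lambda/10}$. So \eqref{Tail} also gives $\|G\|_{L^1H^1_x}\lesssim_J\lambda^{-1}+o(1)$ on $[1,T]$. Moreover $\iint\rho^3\ge J/2$ there, where $\rho=|u|_0^2$.

\medskip
{\bf Step 2: a self-similar Morawetz functional.}
For $\ell\ge1$ put
\[
f(t,z)=\sgn(z)\Big(1-\frac{|z|}{\ell\sqrt t}\Big)_+^2,\qquad\Phi(t,z)=\int_0^zf,\qquad\mathcal L(t)=\sqrt t\,\PP[f]-\frac{\QQ[\Phi]}{8\sqrt t}.
\]
By \eqref{H1}, $|\mathcal L|\lesssim\ell$. Write $\partial_zf=2\delta_0+f_1$. Then
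\[
|f_1|\le\frac2{\ell\sqrt t},\qquad|z|f_1^2\le\frac{4|f|}{\ell\sqrt t},\qquad\partial_tf=-\frac{zf_1}{2t},\qquad\partial_t\frac\Phi{\sqrt t}=-\frac{zf}{2t^{3/2}}.
\]
We differentiate $\mathcal L$ using \eqref{dQ} and \eqref{dP}. The two multiples of $\PP[f]$ cancel. By \eqref{H1} and $\int V\lesssim\|u\|_2^4\|u_x\|_2^2$, the contribution of $f_1$ to \eqref{dP} is $O(\ell^{-1}t^{-3/2})$. Therefore
\[
\mathcal L'\ge\sqrt t\int\rho_x^2+\frac{\QQ[zf]}{16t^{3/2}}-\frac{\PP[zf_1]}{2\sqrt t}-\frac C{\ell t}-C(J,\ell)\|G(t)\|_{H^1_x}.
\]
Since $|p|\le\rho^{1/2}|u_x|_0$, the Cauchy--Schwarz inequality gives
\[
\frac{|\PP[zf_1]|}{2\sqrt t}\le\frac{\QQ[zf]}{16t^{3/2}}+\frac4\ell\|u\|_2^2\|u_x\|_2^2 .
\]
Take $\ell=\sqrt J$, then $\lambda$ large, and then $n$ large. Integrating in time and using \eqref{Pos},
\[
\int_1^T\!\!\int\sqrt t\,\rho^4\lesssim\ell+\frac{\log T}\ell+1\lesssim\sqrt J .
\]
By H\"older's inequality,
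\[
\frac J2\le\iint\rho^3\le\Big(\iint\sqrt t\,\rho^4\Big)^{2/3}\Big(\iint\frac\rho t\Big)^{1/3}\lesssim J^{2/3}.
\]
This is false for large $J$, so $m_c=\infty$. \qed

\subsection{Proof of Proposition \ref{Loc}}

\begin{lemma}\label{Sep}
Given $c,\eta>0$ there are $C,J,\kappa>0$ with the following property. Let $v$ solve a $\kappa$-admissible system on a compact interval $I$ with $\mu(I)\ge J$, and let its mass be at most $m_c+\kappa$ throughout. Suppose that a subinterval $I'$ satisfies $\mu(I')\le4$ and $\mu(I'\cap\{|v|_0^2\le N\})\ge c$. Then, for some $\xi$ independent of $\eta$,
\[
\sup_{t\in I'}\|\mathbf 1_{|D-\xi|>CN}v(t)\|_2\le\eta,\qquad\mu(I'\cap\{|v|_0^2\ge C^2N\})\lesssim\eta^2 .
\]
\end{lemma}

\begin{proof}
Lemma \ref{Amp}, applied in $\HH_0$, gives an interval $Q$ with $|Q|\lesssim_cN$ and a time $t_1\in I'$ with $\|P_Qv(t_1)\|_2\ge c'$. Let $\xi$ be the midpoint of $Q$, and move it to $0$. Put $\beta=\min(c',\eta)^2/2$. The value $m_c-\beta$ is good; let $C_\beta$ be the corresponding bound for $\mu$. Take $\kappa\le\beta$ so small that Theorem \ref{SSThm} applies at this mass. Take $J=4+(2C_\beta^{1/6}+1)^6$, and shrink $I$ around $I'$ so that $\mu(I)=J$.

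Apply Lemma \ref{Gap}(i) with $\lambda_0=|Q|$ and $\gamma$ small in terms of $J$. We obtain $v=a+b$ with $\lambda\lesssim_{c,\eta}N$. Choose $C$ so that $CN\ge2\lambda$, and suppose that the first conclusion fails at some $t_2\in I'$. Then $\|a(t_1)\|_2\ge c'$ and $\|b(t_2)\|_2\ge\eta$. Since $\|a\|_2^2+\|b\|_2^2\le\|v\|_2^2$, both $b(t_1)$ and $a(t_2)$ have mass at most $m_c-\beta$.

Compare $b$ and $a$ with the exact solutions having these data. Lemma \ref{Stab} gives $J^{1/6}\le2C_\beta^{1/6}+C(J)\gamma$, a contradiction.

For the second conclusion, note that $|v_{\le CN}|^2\lesssim CN$. If $C$ is large, then $|v|_0\le2|v_{>CN}|$ on $\{|v|_0^2\ge C^2N\}$. Finally $\iint_{I'}|v_{>CN}|^6\lesssim\eta^2$ by interpolation with $L^4L^\infty$.
\end{proof}

Fix $1\le k\le n$ and let $I'=I_{k-2}\cup\dots\cup I_{k+1}$. Let $N$ be a median of $|v|_0^2$ for the probability measure $\mu$ on $I_{k-1}\times\R$. Lemma \ref{Sep} localizes $v$ on $I'$ at frequency scale $N$ around a point $\xi_k$, which we move to $0$. It remains to show that $N\lesssim N_k$, that is, $|I_k|\lesssim N^{-2}$.

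First, for a large constant $C$,
\begin{equation}\label{Height}
\mu(I_{k+1}\cap\{|v|_0^2\le N/C\})\le\tfrac14 .
\end{equation}
Otherwise Lemma \ref{Sep}, applied with $N/C$, would give $\mu(I'\cap\{|v|_0^2\ge N\})<\frac12$, contrary to the choice of $N$.

Next we find a short interval carrying a fixed amount of $\mu$. Take $\lambda\sim N$, $\lambda\ge N$, so that $\iint_{I'}|v_{>\lambda}|^6\le2^{-8}$, and put $u=v_{\le\lambda}$. Since $\mu(I_{k-1}\cap\{|v|_0^2\ge N\})\ge\frac12$, there are $\tau\in I_{k-1}$ and $x\in\R$ with $|u(\tau,x)|_0\ge\frac12N^{1/2}$. Let $B=[\tau-\beta\lambda^{-2},\tau]\cap I'$. Since $R(t,v)$ is bounded in $L^{6/5}(I'\times\R)$, the equation and Bernstein's inequality give, for $t\in B$,
\[
|u(t,x)-u(\tau,x)|\lesssim\lambda^{5/2}|B|+\lambda^{5/6}|B|^{1/6}\lesssim\beta^{1/6}\lambda^{1/2}.
\]
Fix $\beta$ small. By Bernstein's inequality again, $\int|v(t)|_0^6\,dx\gtrsim\lambda^2$ for $t\in B$. Either $|B|=\beta\lambda^{-2}$ or $B\supset I_{k-2}$, and in both cases $\mu(B)\gtrsim1$. By Lemma \ref{Sep} we even have $\mu(B\cap\{|v|_0^2\le CN\})\gtrsim1$ for a large $C$.

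Now apply \eqref{PC}, with $t_*=\min B-N^{-2}$, to the restriction of $v$ to $t\ge\min B$. This restriction has $\mu$-measure at least $n$. On the set just found, $|\tilde v|_0^2\lesssim1/N$. Lemma \ref{Sep}, applied to $\tilde v$ on the image of $[\min B,\max I_{k+1}]$, gives
\[
\mu\big(I_{k+1}\cap\{(t-t_*)|v|_0^2\ge C'/N\}\big)\le\tfrac14 .
\]
Together with \eqref{Height}, this yields a time $t\in I_{k+1}$ with $t-t_*\le CC'N^{-2}$. Hence $|I_k|\lesssim N^{-2}$. \qed

\subsection{Proof of Proposition \ref{LT}}\label{SubLT}
We move the center to $0$ and omit $t$ from $R$. Put
\[
a=v_{\le\lambda},\quad b=v_{>\lambda},\quad P=\varphi(D/64\lambda),\quad u=Pv=a+Pb,\quad z=Z_I(\lambda).
\]
Say that a function is of \emph{type $v$}, or of \emph{type $b$}, if it is the convolution in $x$ of $v$, or of $b$, with a measure of bounded mass. Minkowski's and H\"older's inequalities give the following rule.

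\medskip
$(*)$ \emph{A product of two factors of type $b$ and four factors of type $v$ is $O(z^2)$ in $L^1(I\times\R)$. This remains true if subproducts are convolved with measures of bounded mass.}
\medskip

On functions with frequencies $O(\lambda)$, $\partial_x$ is $\lambda$ times such a convolution. On functions with frequencies $\sim\lambda$, $\partial_x^{-1}$ is $\lambda^{-1}$ times such a convolution.

The function $u$ solves $(i\partial_t+\partial_x^2)u=R(u)+G$, with $G=PR(v)-R(u)$. Expand in powers of $b$ and use $PR(a)=R(a)$. This gives
\begin{equation}\label{G}
G=G_1+G_2,\qquad G_1=P\,dR(a)[b]-dR(a)[Pb],
\end{equation}
where every term of $G_2$ has at least two factors of type $b$. The part $b_{\le16\lambda}$ cancels in $G_1$. So $G_1$ has frequencies $8\lambda\le|\xi|\le136\lambda$, and it is unchanged if $b$ is replaced by $b_{\le256\lambda}$.

\begin{lemma}\label{Rec}
Let $\Gamma=2^{10}$. If $\eta$ is small and $\|v_{>\eta\lambda}\|_{L^\infty L^2(I)}\le\eta$, then for every $t_0\in I$,
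\[
Z_I(\Gamma\lambda)\le C\|b(t_0)\|_2+C\eta^{1/2}z(1+z)^3.
\]
\end{lemma}

\begin{proof}
By Bernstein's inequality, $a$, $u$ and $b_{\le256\lambda}$ are all $O((\eta\lambda)^{1/2})$ pointwise. Also $\|b\|_{L^\infty L^2}\le\eta$.

\medskip
{\bf Step 1: a bilinear estimate.}
Let $\nu\ge\Gamma\lambda$. Let $w\in X(I)$ have frequencies in $[\nu/2,2\nu]$ or in $[-2\nu,-\nu/2]$, and put $g=(i\partial_t+\partial_x^2)w$. We claim that
\begin{equation}\label{DivCurl}
\Theta:=\sup_h\iint|w(t,x+h)|^2|u(t,x)|^2\lesssim\nu^{-1}\Big((1+z^2)\|w\|_{L^\infty L^2}^2+\big\||w||g|\big\|_{L^1L^1}\Big).
\end{equation}

With inner products in $\HH_1$,
\[
\partial_t|w|^2+2\partial_x\im\langle w_x,w\rangle=2\im\langle g,w\rangle,\qquad
\partial_t|u|^2+2\partial_x\im\langle u_x,u\rangle=s_1+s_2,
\]
where $s_1=2\im\langle G_1,a\rangle$. The remainder $s_2$ consists of terms covered by $(*)$ and the term $2\im\langle R(u),u\rangle$, which is $O(n^{-2}\cdot n)$ in $L^1L^1$ by (A3). So $\|s_2\|_{L^1L^1}\lesssim1+z^2$.

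Differentiate the bounded quantity $\iint_{x_1>x_2}|w(x_1)|^2|u(x_2)|^2$ in time. In an orthonormal basis of $\HH_1$, the flux terms give
\[
2\int\big(|u|^2\im\langle w_x,w\rangle-|w|^2\im\langle u_x,u\rangle\big)dx=2\sum_{i,j}\int D(w_i\bar u_j)\,\overline{w_i\bar u_j}\,dx .
\]
The frequencies of $w_i\bar u_j$ have a fixed sign and modulus at least $\nu/4$. This expression therefore has a fixed sign and modulus at least $\frac\nu2\int|w|^2|u|^2$.

After integration in time, the boundary terms and the terms containing $g$ or $s_2$ are bounded by the bracket in \eqref{DivCurl}. The function $s_1$ has frequencies $\sim\lambda$, and it contributes $\iint|w|^2\partial_x^{-1}s_1$. Bound $b_{\le256\lambda}$ and three of the five factors $a$ pointwise. Since $a=u_{\le\lambda}$ is an average of translates of $u$, this contribution is $O(\eta^2\lambda\Theta)$. The same argument applies to every translate of $w$. As $\Theta$ is finite, we can absorb the last term, and \eqref{DivCurl} follows.

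\medskip
{\bf Step 2: the Strichartz norm.}
Decompose $(e^{it\partial_x^2}f)_{>\Gamma\lambda}$ into dyadic pieces with frequencies of one sign, and apply \eqref{DivCurl} with $g=0$:
\[
\big\||a|^2(e^{it\partial_x^2}f)_{>\Gamma\lambda}\big\|_{L^2L^2}\lesssim\sum_{\nu\ge\Gamma\lambda}(\eta\lambda/\nu)^{1/2}(1+z)\|f\|_2\lesssim\eta^{1/2}(1+z)\|f\|_2 .
\]
Now $R(v)_{>\Gamma\lambda}=(R(v)-R(a))_{>\Gamma\lambda}$, and $|R(v)-R(a)|\lesssim|a|^4|b|+|b|^5$. For the first part use Lemma \ref{CK} with $\omega=|a|^2$ and $\big\||a|^2|b|\big\|_{L^2L^2}\lesssim z$. For the second use $\big\||b|^5\big\|_{L^1L^2}\le\|b\|_{L^4L^\infty}^4\|b\|_{L^\infty L^2}\le\eta z^4$. This gives
\[
\|v_{>\Gamma\lambda}\|_\St\lesssim\|b(t_0)\|_2+\eta^{1/2}z(1+z)+\eta z^4 .
\]

\medskip
{\bf Step 3: the weighted norm.}
Let $w$ be a dyadic piece of $v_{>\Gamma\lambda}$ with frequencies of one sign. It is of type $b$, and $g$ is the corresponding piece of $R(v)-R(a)$. By $(*)$, $\big\||w||g|\big\|_{L^1L^1}\lesssim z^2$. Summing \eqref{DivCurl} as in Step 2,
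\[
\sup_h\big\||v_{>\Gamma\lambda}(\cdot+h)||u|^2\big\|_{L^2L^2}\lesssim\eta^{1/2}z(1+z).
\]
Finally $v-u$ is of type $b$. Replacing $|u|^2$ by $|v|^2$ therefore adds at most $C\|b\|_{L^6L^6}^3\le C\eta z^2$.
\end{proof}

We show the center in the notation for a moment. The quantity $Z_I$ is subadditive in $I$, and $Z_{I_k}\le C_0$ for every $\lambda$ and every center. Writing one projection as a convolution of the other, we also have
\begin{equation}\label{Mono}
Z_I(\lambda';\xi')\le C_*Z_I(\lambda;\xi)\qquad\text{if }\lambda'\ge2\lambda+|\xi-\xi'|,
\end{equation}
with an absolute constant $C_*\ge1$.

Fix $\eta$ small in terms of $C_0$, $C_*$ and the constant of Lemma \ref{Rec}. By \eqref{Drift}, all the $\xi_k$ with $k_1\le k\le k_2$ lie within $O(K)$ of each other. By Proposition \ref{Loc}, there is then $C_2=C_2(\eta)$ such that the hypothesis of Lemma \ref{Rec} holds for all $\lambda\ge C_2K/\Gamma$ and all these centers.

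We claim that $Z_I(C_2K;\xi_k)\le C_0$, and argue by induction on $k_2-k_1$. The case $k_1=k_2$ is known. Otherwise, group the intervals greedily into at most $16\Gamma+1$ consecutive blocks, each of which is either a single interval or has $\sum N_j\le K/(8\Gamma)$. Each block has fewer intervals than $I$. Put $\lambda=C_2K/\Gamma$. If $C_2$ is large, the induction hypothesis and \eqref{Mono} bound $Z(\lambda;\xi_k)$ on each block by $C_*C_0$. Hence $z\le(16\Gamma+1)C_*C_0$. Lemma \ref{Rec} and the choice of $\eta$ give $Z_I(\Gamma\lambda;\xi_k)\le C_0$, which proves the claim.

By \eqref{Mono}, $Z_I(\lambda)\le C_*C_0$ for all $\lambda\ge C_1K$, where $C_1=2C_2$. For these $\lambda$, Lemma \ref{Rec} and the choice of $\eta$ now give
\[
Z_I(\Gamma\lambda)\le C\|v_{>K}(t_0)\|_2+\Gamma^{-2}Z_I(\lambda).
\]
Iterating this inequality proves the proposition. \qed

\subsection{Proof of Proposition \ref{Conv}}
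Let $A\ge C_1$ be large and $\eta$ small. We may assume that $K\ge C(\eta)N_{k_1}$, since otherwise there is nothing to prove. Use the center $\xi_{k_1}=0$, take $\lambda=AK$, and keep the notation of Section \ref{SubLT}. Propositions \ref{Loc} and \ref{LT} give $z\lesssim A^{-2}+\eta$. We integrate \eqref{dP} over $I$, for $u$ and $f=\sgn$.

Since $z$ is small, $\iint_{I_k}\rho^3\ge\frac12$ for $k_1\le k\le k_2$. By H\"older's inequality, $\iint_{I_k}\rho^4\gtrsim|I_k|^{-1/2}=N_k$. By \eqref{Pos}, the main term is $\gtrsim K$.

The quantity $\PP[\sgn]$ is unchanged when $p$ is replaced by $p-\xi\rho$. For $t\in I_k$, Proposition \ref{Loc} thus gives
\[
|\PP[\sgn]|\lesssim\|(D-\xi_k)u\|_2\lesssim C(\eta)N_k+\eta\lambda.
\]

It remains to bound the errors. Let $s_1$ and $\sigma_1$ be the expressions $s$ and $\sigma$ with $(G,u)$ replaced by $(G_1,a)$. By \eqref{G} and $(*)$,
\[
\lambda\|s-s_1\|_{L^1L^1}+\|\sigma-\sigma_1\|_{L^1L^1}\lesssim\lambda z^2 .
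\]
Since $\|\rho\|_1\lesssim1$ and $\|p\|_1\lesssim\lambda$, these parts contribute $O(\lambda z^2)$. The remaining error is
\[
2\iint\big(p\,\partial_x^{-1}s_1-\rho\,\partial_x^{-1}\sigma_1\big)\,dx\,dt .
\]
Both $s_1$ and $\sigma_1$ have frequencies $|\xi|\ge6\lambda$, whereas $|a|_0^2$ and $\im\langle a_x,a\rangle_0$ have frequencies $|\xi|\le4\lambda$. We may therefore subtract the latter from $\rho$ and $p$. Each remaining term has eight factors, two of them of type $b$, and one $\partial_x$ balancing $\partial_x^{-1}$. Bound two factors $a$ pointwise by $O(\lambda^{1/2})$ and apply $(*)$. This again gives $O(\lambda z^2)$.

Altogether,
\[
K\lesssim C(\eta)(N_{k_1}+N_{k_2})+AK\big(\eta+(A^{-2}+\eta)^2\big).
\]
Choose $A$ large and then $\eta$ small to absorb the last term. \qed

\section{Appendix: Non-scattering solutions near the flat cylinder}

We prove Proposition \ref{Counter} by the classical construction of nonlinear bound states in a potential well \cite{RW}. Let $w\in C_c^\infty(\R)$ be arbitrarily small, with $0\le w<1$ and $w\not\equiv0$. The metric
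\[
dx^2+(1-w(x))^{-1}dy_1^2+(1-w(x))\,dy_2^2
\]
on $\R\times\T^2$ has the standard volume form. For real $\phi$, the function $u=e^{-i(1+\omega)t}e^{iy_1}\phi(x)$ solves the quintic equation if and only if
\begin{equation}\label{ODE}
-\phi''-w\phi+\phi^5=\omega\phi .
\end{equation}

In one dimension, $-\partial_x^2-w$ has a lowest eigenvalue $-\kappa<0$. Let $-\kappa<\omega<0$. The functional
\[
\int\Big(\tfrac12(\phi'^2-w\phi^2-\omega\phi^2)+\tfrac16\phi^6\Big)dx
\]
is coercive and weakly lower semicontinuous on $H^1(\R)$, because $w$ has compact support. It is negative on small nonzero multiples of the ground state. So it has a nonzero minimizer $\phi$, which solves \eqref{ODE}. Multiplying \eqref{ODE} by $\phi$ gives
\[
\|\phi\|_6^6\le(\omega+\kappa)\|\phi\|_2^2,\qquad\|\phi'\|_2^2+|\omega|\|\phi\|_2^2\le\int w\phi^2\lesssim_w\|\phi\|_6^2 .
\]
Hence $\|\phi\|_{H^1}\to0$ as $\omega\downarrow-\kappa$.

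Suppose that $e^{-it\Delta}u(t)=e^{-it(\Delta+1+\omega)}u(0)$ converges in $L^2$ as $t\to\infty$. Then $u(0)$ is fixed by this unitary group, so $(\Delta+1+\omega)u(0)=0$. But the equation gives $(\Delta+1+\omega)u(0)=F(u(0))\ne0$. Thus $u$ does not scatter. \qed

\end{document}
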